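\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Distance labels and routing tables of logarithmic length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The labeling theorem of [Thorup, Zwick 2005] assigns $O(\log^2 n)$ bits to each point of an $n$-point metric space of polynomial spread, so that the labels of two points determine their distance up to a factor $O(\log n)$. For labels of $O(\log n)$ bits, only polynomial approximation was known. We show that $O(\e^{-1}\log n)$ bits suffice for approximation $O(\log^{1+\e}n)$. For fixed $\e$ the length is optimal, and at this length no scheme has approximation $o(\log n)$. The proof adapts the accounting by heaviest balls that underlies Bartal's Ramsey decomposition and the ultrametric skeletons of [Mendel 2021]. The same accounting gives a routing scheme for general graphs with polylogarithmic stretch whose tables, labels and headers all have $O(\log n)$ bits.
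\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\M(n,\Phi)$ be the class of $n$-point metric spaces whose nonzero distances lie in $[1,\Phi]$. A \emph{distance labeling scheme} of length $L$ and stretch $k$ for this class consists of a function $\delta$ of two binary strings, called the \emph{decoder}, and, for each $(X,d)\in\M(n,\Phi)$, labels $(\ell(x))_{x\in X}$ of at most $L$ bits such that
\[
d(x,y)\le\delta(\ell(x),\ell(y))\le k\,d(x,y)\qquad(x,y\in X).
\]
The decoder may depend on the parameters of the scheme, but not on $X$. We write $B(x,r)$ for the closed ball and $\log$ for the logarithm to base $2$. A \emph{word} is $\lceil\log n\rceil$ bits. Approximate distance labels go back to Peleg~\cite{Peleg}, see also~\cite{GKKPP}. The benchmark for general spaces is the following theorem.

\begin{theorem}[\cite{TZ05}]\label{thm:TZ}
For every integer $k\ge1$, the spaces in $\M(n,\Phi)$ with integer distances have a labeling scheme of stretch $2k-1$ and length $O(n^{1/k}\log^{1-1/k}n\cdot\log(n\Phi))$.
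\end{theorem}

Suppose that $\Phi=n^{O(1)}$. The bound above stops improving at $k\approx\log n$, where it is $O(\log n)$ words. The only evident lower bound in that range is about one word, since distinct points need distinct labels. The distance oracle of Mendel and Naor~\cite{MN} has stretch $O(\log n)$ and uses $O(1)$ words per point, but a query reads memory that belongs to neither of its two points.

Elkin, Neiman and Wulff-Nilsen~\cite{ENW} went below $\log n$ words per label by letting the stretch grow. The covers by $k$ trees of Bartal, Fandina and Neiman~\cite{BFN} give labels of $O(k)$ words with stretch $O(n^{1/k}\log^{1-1/k}n)$. In both cases a constant number of words comes with polynomial stretch. For tree covers this is unavoidable~\cite{CTX,CHTX}. As far as we know, the shortest labels with polylogarithmic stretch had order $\log^2n/\log\log n$ bits, and it was open whether a constant number of words can suffice.

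\subsection{Labels of a constant number of words}
Our main result is that it can.

\begin{theorem}\label{thm:main}
For every $n\ge2$, $\Phi\ge1$ and $\e\in(0,1]$, the class $\M(n,\Phi)$ has a distance labeling scheme with the following parameters.
\begin{itemize}
\item The stretch is $O(\log^{1+\e}n)$.
\item The length is $O\bigl(\e^{-1}\log n\cdot\log\bigl(2+\frac{\log\Phi}{\log n}\bigr)\bigr)$.
\end{itemize}
The implied constants are universal. The labels can be computed in randomized polynomial time, and the decoder runs in polynomial time.
\end{theorem}

Taking $\e$ fixed, or $\e=1/\log\log n$, gives the two ends of the trade-off.

\begin{corollary}\label{cor:main}
Connected $n$-vertex graphs with edge lengths in $[1,n^{O(1)}]$ have distance labels of $O(\log n)$ bits with stretch $O(\log^{1+\e}n)$, for every fixed $\e>0$. They also have labels of $O(\log n\log\log n)$ bits with stretch $O(\log n)$.
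\end{corollary}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{sec:remarks} we check that labels of $O(\log n)$ bits force stretch $\Omega(\log n)$. Thus the optimal stretch of such labels is determined up to an arbitrarily small power of $\log n$. Our argument does not remove that last factor.

\begin{conjecture}\label{conj}
For $\Phi=n^{O(1)}$, length $O(\log n)$ and stretch $O(\log n)$ can be achieved simultaneously.
\end{conjecture}

In Section~\ref{sec:routing} we answer the corresponding question for routing: tables, labels and headers of $O(\log n)$ bits suffice for polylogarithmic stretch in general graphs.

\subsection{The heaviest ball}
Mendel~\cite{Mendel} builds an ultrametric skeleton by applying Bartal's Ramsey decomposition~\cite{Bartal} from the top scale down. Each cluster $Z$ is assigned the mass $\mu^*(Z)$ of its heaviest small ball. One step loses a power of the ratio between the values of $\mu^*$ before and after it. These ratios cancel along the hierarchy, so the total loss does not depend on the number of scales. Related cancellations appear in~\cite{FRT,MN}.

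We apply this accounting to the counting measure, and pay in bits instead of mass. At each scale we repeatedly select a heaviest ball among those that are still available.

\begin{lemma}\label{lem:net}
Let $(X,d)$ be a finite metric space and $r>0$. There are an ordered subset $Z\subseteq X$, whose elements we call \emph{centers}, and a map $z:X\to Z$ with the following properties.
\begin{enumerate}
\item[(A)] The balls $B(u,r)$, $u\in Z$, are pairwise disjoint.
\item[(B)] $d(x,z(x))\le2r$ and $|B(z(x),r)|\ge|B(x,r)|$ for every $x\in X$.
\item[(C)] For $x\in X$ and $A>0$, the number of centers that lie within distance $A$ of $z(x)$ and precede or equal $z(x)$ is at most $|B(x,A+3r)|/|B(x,r)|$.
\end{enumerate}
\end{lemma}

The cancellation takes the following form. If $|X|=n$, $a>0$, $q>1$, and $w\ge1$ is an integer, then for every $x\in X$ and $N\ge0$,
\begin{equation}\label{eq:telescope}
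\prod_{j=0}^N\frac{|B(x,aq^{j+w})|}{|B(x,aq^j)|}
=\prod_{i=0}^{w-1}\frac{|B(x,aq^{N+1+i})|}{|B(x,aq^i)|}\le n^w.
\end{equation}

In outline, the proof of Theorem~\ref{thm:main} runs as follows. The decoder descends through the scales, and at each one it asks whether the two points are near or far. Hashing random partitions into bits is a standard way to answer one such question~\cite{KOR,EHK}. Making the answer correct for all pairs ordinarily takes $\log n$ bits per scale. However, the previous answer has already confined the two points to a ball. If the lighter of two centers is made responsible for telling them apart, then by~(C) the number of its rivals is at most a ratio of ball masses. It needs only about the logarithm of that ratio in bits, and by~\eqref{eq:telescope} these logarithms sum to $O(w\log n)$.

Unlike in a Ramsey theorem, no point may be discarded, and two points may have very different budgets at the same scale. We therefore let each center use as many bits as it happens to need, rounded up to a power of two. A point with a long string also copies, for each shorter length, the string of one nearby center of that length. This increases its cost by only a constant factor, and lets the decoder always compare strings of equal length.

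\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout, $(X,d)$ is a metric space with $n\ge2$ points, and $D=5000\log n$.

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Scan $X$ in nonincreasing order of $|B(x,r)|$. Make a point a center if its distance from every earlier center exceeds $2r$. This gives~(A). Let $z(x)=x$ if $x$ is a center, and otherwise let $z(x)$ be an earlier center within distance $2r$. This gives~(B). The $r$-balls around the centers counted in~(C) are disjoint, have at least $|B(x,r)|$ points each, and lie in $B(x,A+3r)$.
\end{proof}

Our random partitions come from the exponential shifts of~\cite{MPX,MPVX}.

\begin{definition}[Shifts]\label{def:shifts}
Given $\beta,s>0$, let $(\xi_c)_{c\in X}$ be independent exponential variables of rate $\beta$. Put
\[
f_c(x)=\xi_c-d(c,x),\qquad f(x)=\max_{c\in X}f_c(x),\qquad K(x)=\{c\in X:\ f_c(x)\ge f(x)-s\}.
\]
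Let $c(x)$ be the almost surely unique point at which the maximum is attained.
\end{definition}

\begin{lemma}\label{lem:shifts}
For all $x,y\in X$ the following hold.
\begin{enumerate}
\item[(A)] $\Pr[\,|K(x)|>m\,]\le(\beta s)^m$ for every integer $m\ge0$.
\item[(B)] If $d(x,y)\le s/2$, then $c(y)\in K(x)$.
\item[(C)] $d(x,c(x))\le\max_c\xi_c$, and $d(x,u)\le s+\max_c\xi_c$ for every $u\in K(x)$.
\item[(D)] If $u\in K(x)$ and $d(u,y)+d(y,x)=d(u,x)$, then $u\in K(y)$.
\end{enumerate}
\end{lemma}

Lemma~\ref{lem:shifts} is known. Its short proof is given in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:colour}
For every $r>0$ there is a random function $\chi:X\to\{0,1\}$ such that:
\begin{enumerate}
\item[(A)] for each $x\in X$, $\chi$ is constant on $B(x,6r)$ with probability at least $15/16$;
\item[(B)] if $d(x,y)>(D-5)r$, then $\Pr[\chi(x)\ne\chi(y)]=1/2$.
\end{enumerate}
\end{lemma}

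\begin{proof}
Use Definition~\ref{def:shifts} with $s=12r$ and $\beta=1/(32s)$. If $\max_c\xi_c\le6\beta^{-1}\log n$, partition $X$ into the fibers of $x\mapsto c(x)$. Otherwise partition it into singletons. The second case has probability at most $ne^{-6\log n}\le n^{-5}\le1/32$. Color the parts by independent fair bits.

By Lemma~\ref{lem:shifts}(C), every part has diameter at most $4608\,r\log n\le(D-5)r$, which gives~(B). By Lemma~\ref{lem:shifts}(A), $|K(x)|=1$ with probability at least $31/32$. In that event $c(\cdot)$ is constant on $B(x,6r)$, by Lemma~\ref{lem:shifts}(B). This gives~(A).
\end{proof}

The next lemma handles one scale. A family of strings is \emph{self-delimiting} if none of them is a proper prefix of another.

\begin{lemma}\label{lem:tags}
There is a fixed procedure, the \emph{test}, which reads two strings and answers ``near'' or ``far'', with the following property. Let $r>0$ and $R\ge Dr$, and put
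\[
G(x)=\frac{|B(x,3R)|}{|B(x,r)|}.
\]
Then one can assign to each $x\in X$ a random integer $T(x)\ge0$ and a random string, its \emph{tag}, so that:
\begin{enumerate}
\item[(A)] The tag of $x$ is empty if $T(x)=0$. Otherwise it has $O(T(x))$ bits and belongs to a fixed self-delimiting family.
\item[(B)] If $d(x,y)\le r$, the test answers ``near'' on the tags of $x$ and $y$.
\item[(C)] If $d(x,y)\le R$ and the test answers ``near'', then $d(x,y)\le Dr$.
\item[(D)] $\E\,2^{T(x)/40}\le G(x)^{3/2}$ for every $x\in X$.
\end{enumerate}
Items (A), (B) and (C) hold almost surely.
\end{lemma}

\begin{proof}
Take the centers of Lemma~\ref{lem:net} at radius $r$, and independent copies $\chi_1,\chi_2,\ldots$ of the function in Lemma~\ref{lem:colour}. For a center $u$ and $T\in\{0,1,2,4,8,\ldots\}$, let
\[
\sigma_T(u)=(\chi_1(u),\ldots,\chi_T(u)).
\]
Call $u$ \emph{$T$-good} if both of the following hold.
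\begin{enumerate}
\item[(i)] At most $T/4$ of the functions $\chi_1,\ldots,\chi_T$ are nonconstant on $B(u,6r)$.
\item[(ii)] For every earlier center $v$ with $(D-5)r<d(u,v)\le2R$, the strings $\sigma_T(u)$ and $\sigma_T(v)$ differ in more than $T/4$ positions.
\end{enumerate}
The \emph{class} of $u$ is the least such $T$ for which $u$ is $T$-good. Let $T(x)$ be the class of $z(x)$.

Item (D). By Lemma~\ref{lem:net}(C), at most $G(x)-1$ centers precede $z(x)$ and lie within distance $2R$ of it. If $G(x)<2$ there are none, so $z(x)$ is $0$-good and (D) holds.

Suppose that $G=G(x)\ge2$, and let $T\ge1$. By Hoeffding's inequality, (i) fails for $z(x)$ with probability at most $e^{-2(3/16)^2T}\le2^{-T/10}$. For a fixed $v$, (ii) fails with probability at most $e^{-T/8}\le2^{-T/10}$. Hence $z(x)$ fails to be $T$-good with probability at most $G2^{-T/10}$. In particular, all classes are almost surely finite. For $t\ge2$ there is a power of two in $(t/2,t]$, and therefore
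\[
\Pr[T(x)>t]\le G\,2^{-t/20}.
\]
For $0\le t<2$ this bound exceeds $1$, so it holds there as well. Thus $Y=2^{T(x)/40}$ satisfies $\Pr[Y>y]\le Gy^{-2}$ for $y\ge1$, and
\[
\E Y\le\sqrt G+\int_{\sqrt G}^\infty\frac{G}{y^2}\,dy=2\sqrt G\le G^{3/2}.
\]

Item (A). The tag of $x$ has one \emph{entry} for each $T\in\{0,1,2,4,\ldots\}$ with $T\le T(x)$. The entry for $T=T(x)$ is $\sigma_T(z(x))$. For $T<T(x)$, the entry is $\sigma_T(u)$, where $u$ is any center of class $T$ in $B(x,3r)$. If there is no such center, the entry is marked as absent.

When $T(x)\ge1$ we write $T(x)$ in unary, followed by the entries, each preceded by a bit that says whether it is present. The lengths of the entries form a geometric sequence, so this takes $O(T(x))$ bits. When $T(x)=0$ the only entry is present and empty, and we use the empty tag.

We now define the test. Name the two points so that $T=T(x)\le T(y)$. If the entry of $y$ for $T$ is absent, answer ``far''. Otherwise that entry is $\sigma_T(u)$ for a center $u\in B(y,3r)$ of class $T$. Answer ``near'' if and only if it differs from $\sigma_T(z(x))$ in at most $T/4$ positions.

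Item (B). If $d(x,y)\le r$, then $z(x)$ is a center of class $T$ in $B(y,3r)$. So the entry of $y$ is present, and $d(u,z(x))\le6r$. Condition (i) for $z(x)$ shows that the answer is ``near''.

Item (C). Here $d(u,z(x))\le R+5r\le2R$, and both $u$ and $z(x)$ are $T$-good. If their distance exceeded $(D-5)r$, the later of the two would violate~(ii). Hence $d(x,y)\le2r+(D-5)r+3r=Dr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $q=2\log^\e n$ and $N=\lceil\log_q\Phi\rceil$, and for $j\ge0$ let
\begin{equation}\label{eq:scales}
r_j=\frac{q^j}{2D},\qquad R_j=qDr_j=Dr_{j+1}.
\end{equation}
Then $Dr_0<1$ and $R_N\ge\Phi$. For $j=0,\ldots,N$, apply Lemma~\ref{lem:tags} with $r=r_j$ and $R=R_j$, independently for different $j$. Write $T_j(x)$ and $G_j(x)$ for the resulting quantities. The label of $x$ lists its nonempty tags together with their indices $j$.

The decoder finds the largest $j$ at which the test answers ``far'' and outputs $R_j$. If there is no such $j$, it outputs $0$. To check this, note that $d(x,y)\le R_N$. If $d(x,y)\le R_j$ and test $j$ answers ``near'', then $d(x,y)\le Dr_j$ by Lemma~\ref{lem:tags}(C), and $Dr_j=R_{j-1}$ when $j\ge1$. So if all tests answer ``near'', then $d(x,y)<1$ and $x=y$. Otherwise, at the index $j$ chosen by the decoder we have $d(x,y)\le R_j$, and also $d(x,y)>r_j$ by Lemma~\ref{lem:tags}(B). The stretch is therefore at most $qD=O(\log^{1+\e}n)$.

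It remains to bound the length. Let $w=\lceil\log_q(3qD)\rceil$. Then $3R_j\le r_{j+w}$, and
\[
w\le2+\frac{14+\log\log n}{1+\e\log\log n}\le\frac{17}{\e}.
\]
By independence, Lemma~\ref{lem:tags}(D) and~\eqref{eq:telescope},
\[
\E\,2^{\sum_jT_j(x)/40}\le\prod_{j=0}^NG_j(x)^{3/2}\le n^{3w/2}.
\]
Set $M=140\,w\log n$. By Markov's inequality, $\sum_jT_j(x)>M$ has probability at most $n^{-2w}\le n^{-2}$. So with probability at least $1/2$,
\begin{equation}\label{eq:budget}
\sum_{j=0}^NT_j(x)\le M\qquad\text{for every }x\in X.
\end{equation}

Fix such an outcome. The tags of a point have $O(M)$ bits in total, and $m\le M$ of them are nonempty. Encode their indices by successive differences, starting from $-1$, using a self-delimiting code with at most $1+2\log\gamma$ bits for a difference $\gamma$. The differences sum to at most $N+1$. By concavity their codes take $O(m\log(2+(N+1)/m))$ bits, and this expression increases with $m$. Since $M\ge\log n$ and $N\le1+\log\Phi$, the whole label has
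\[
O\Bigl(M\log\Bigl(2+\frac{\log\Phi}{\log n}\Bigr)\Bigr)
\]
bits, as claimed.

To compute the labels, sample only $\chi_1,\ldots,\chi_{\lfloor M\rfloor}$ at each scale, and start again if~\eqref{eq:budget} fails.
\end{proof}

\section{Remarks}\label{sec:remarks}

The usual argument with graphs of high girth shows that labels of $O(\log n)$ bits require stretch $\Omega(\log n/\log\log n)$. Counting all graphs of bounded degree removes the denominator. This may well be folklore.

\begin{proposition}\label{prop:lower}
Let $C\ge1$. If connected unweighted $n$-vertex graphs have a labeling scheme of length $C\log n$ and stretch $k$, then
\[
k\ge\frac{\log n-4}{2\log(4C+5)}.
\]
\end{proposition}

\begin{proof}
Let $a=\lceil2C\rceil$. To permutations $\pi_1,\ldots,\pi_a$ of $\{1,\ldots,n\}$ associate the graph with edges $\{i,i+1\}$ and $\{i,\pi_b(i)\}$, omitting loops. Its degrees are at most $2a+2$, so its balls of radius $k$ have at most $(2a+3)^k$ points.

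The labels of this graph determine the sets $N_i=\{j:\delta(\ell(i),\ell(j))\le k\}$. The set $N_i$ lies in the ball of radius $k$ around $i$, and it contains every $\pi_b(i)$. Hence at most $(2a+3)^{kan}$ tuples of permutations receive the same labeling. There are at most $2^{(1+C\log n)n}$ labelings, so
\[
(n/e)^{an}\le(n!)^a\le2^{(1+C\log n)n}(2a+3)^{kan}.
\]
Taking logarithms and dividing by $an$ gives $k\log(2a+3)\ge\frac12\log n-2$. Finally, $2a+3\le4C+5$.
\end{proof}

The parameter $\e$ enters the proof of Theorem~\ref{thm:main} for one reason. A test distinguishes centers at resolution $r$ throughout a ball of radius about $qDr$. Each increase in $|B(x,\cdot)|$ is therefore paid for by $w\approx\log_qD$ consecutive tests. Spacing the scales more widely reduces $w$ and increases the stretch. A similar trade-off, between dimension and distortion, occurs in embeddings of doubling spaces~\cite{ABN}. Conjecture~\ref{conj} asks whether it can be avoided here.

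\section{Routing with tables of logarithmic length}\label{sec:routing}

Let $G$ be a connected $n$-vertex graph with edge lengths in $[1,n^\kappa]$. In this section implied constants may depend on $\kappa$. At each vertex the incident edges carry \emph{port numbers} from $1$ to the degree, which the scheme cannot choose.

\begin{definition}[Routing scheme]
A routing scheme gives every vertex a \emph{label} and a \emph{table}. A packet for $y$ starts at a vertex $x$, with the label of $y$ as its \emph{header}. At each vertex a fixed procedure reads the table and the header, may rewrite the header, and either chooses a port or stops. The scheme has stretch $k$ if the packet always stops at $y$ after traveling a distance of at most $k\,d_G(x,y)$.
\end{definition}

The schemes of~\cite{AP,TZ01,ACEFN} achieve polylogarithmic stretch by storing routing information for many trees at each vertex, which takes a growing number of words. With a constant number of words, the scheme of~\cite{ENW} has polynomial stretch.

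\begin{theorem}\label{thm:routing}
Every such graph has a routing scheme of stretch $O(\log^6n)$ in which every label, table and header has $O(\log n)$ bits.
\end{theorem}

We have not tried to optimize the exponent. The packet approaches its target through centers at finer and finer scales, as in schemes for doubling spaces~\cite{AGGM}. It searches trees by trial and return, as in~\cite{AP}. Theorem~\ref{thm:main} tells it when a trial has made progress, and Lemma~\ref{lem:net} keeps the directions short. We use two auxiliary lemmas, both proved in Appendix~\ref{sec:appendix}. The first combines a sparse spanner with a standard degree reduction.

\begin{lemma}\label{lem:degree}
There is a connected multigraph $H$ on the vertices of $G$, of maximum degree at most $7$, such that $d_G\le d_H\le O(\log^2n)\,d_G$. Every edge of $H$ represents a walk in $G$ of the same length with one or two edges.
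\end{lemma}

The second is a variant of heavy-path routing in trees~\cite{FG,TZ01}, arranged so that the records at the vertices are very short.

\begin{lemma}\label{lem:tree}
Consider a rooted tree of maximum degree at most $7$, with positive integer weights $\omega(v)$ of total $W\le2n$. Each vertex $v$ can be given a record of $O(\log\log n)$ bits and an \emph{address} of $O(1+\log(W/\omega(v)))$ bits so that a packet with $O(\log n)$ bits of memory, reading only records, can do the following.
\begin{enumerate}
\item[(A)] Starting at the root with the address of $v$, descend to $v$ and stop. Given an address from another such tree, it descends along some path and stops.
\item[(B)] Starting at $v$, climb to the root and compute the address of $v$ on the way.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
We may assume that $n\ge16$. Take $H$ from Lemma~\ref{lem:degree}. Each vertex stores the one or two port numbers needed for each of its edges in $H$. The header carries the second port number to the intermediate vertex. This costs $O(\log n)$ bits, so it suffices to route in $H$ with stretch $O(\log^4n)$. From now on, distances and balls refer to $d=d_H$.

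Apply Theorem~\ref{thm:main} to $d$ with $\e=1/2$, and keep the notation~\eqref{eq:scales}. Thus
\[
q=2\sqrt{\log n}\ge4,\qquad N=O(\log n/\log\log n).
\]
The stretch of these distance labels is at most $S=qD$, and each nonzero estimate is one of the numbers $R_j=Sr_j$. Put the distance label of each vertex in both its table and its routing label.

\emph{The trees.} For $j=0,\ldots,N$, independently apply Definition~\ref{def:shifts} with $s=2R_j$ and $\beta=1/(qs)$. Denote the results by $K_j(x)$ and $c_j(x)$. By Lemma~\ref{lem:shifts}(D), each nonempty set $\{x:u\in K_j(x)\}$ is spanned by a shortest-path tree of $H$ rooted at $u$. These are the trees of scale $j$. The one rooted at $c_j(y)$ is the \emph{home tree} of $y$. By Lemma~\ref{lem:shifts}(B) it contains $B(y,R_j)$.

With probability at least $3/4$, at every scale all shifts are at most $\beta^{-1}\ln(4n(N+1))$. By Lemma~\ref{lem:shifts}(C), the trees of scale $j$ then have radius at most $\Lambda R_j$, where $1\le\Lambda=O(q\log n)$. Also, by Lemma~\ref{lem:shifts}(A),
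\[
\E\,q^{(|K_j(x)|-1)/2}\le\sum_{m\ge0}q^{-m/2}\le2\le q^{1/2}.
\]
Independence and Markov's inequality show that, except with probability $n^{-3}$,
\begin{equation}\label{eq:overlap}
\sum_{j=0}^N|K_j(x)|\le2(N+1)+6\log_qn=O(\log n/\log\log n).
\end{equation}
Fix an outcome in which the radius bounds hold and~\eqref{eq:overlap} holds for all $x$.

\emph{The tables.} For each $j$, apply Lemma~\ref{lem:net} with radius $r_j/4$, and call the resulting map $z_j$. In the trees of scale $j$, give a center $v$ the weight $|B(v,r_j/4)|$, and give every other vertex weight $1$. By Lemma~\ref{lem:net}(A) the total weight of a tree is at most $2n$, so Lemma~\ref{lem:tree} applies.

Each vertex numbers the trees that contain it. For each of them it stores the scale, its record, and the numbers that its tree neighbors use for the same tree. The last item lets a packet remain in one tree as it moves. This is $O(\log\log n)$ bits per tree, and $O(\log n)$ bits in all by~\eqref{eq:overlap}.

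\emph{The labels.} For each $j$, the label of $y$ contains the address of $z_j(y)$ in the home tree of $y$. That vertex belongs to the home tree because $d(y,z_j(y))\le r_j/2\le R_j$. By Lemma~\ref{lem:net}(A), the weight of the tree is at most $2|B(y,3\Lambda R_j)|$. By Lemma~\ref{lem:net}(B), the weight of $z_j(y)$ is at least $|B(y,r_j/4)|$. So the address has
\[
O\Bigl(1+\log\frac{|B(y,3\Lambda R_j)|}{|B(y,r_j/4)|}\Bigr)
\]
bits. The ratio of the two radii is $12\Lambda S=O(q^6)$. Hence~\eqref{eq:telescope} applies with $w=O(1)$, and the addresses have $O(\log n)$ bits in total.

\emph{The route.} A phase begins at a vertex $x$ by estimating $d(x,y)$ from the distance labels. If the estimate is $0$, the packet stops. Otherwise it is some $R_j$, and the packet tries the trees of scale $j$ containing $x$, one after another. A trial has three steps.
\begin{enumerate}
\item Climb to the root, saving the address of $x$.
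\item Descend according to the $j$-th address in the label of $y$.
\item If the estimate at the vertex reached is less than $R_j$, begin a new phase there. Otherwise climb to the root and return to $x$ by the saved address.
\end{enumerate}
All of this needs a header of $O(\log n)$ bits.

Since $d(x,y)\le R_j$, the home tree of $y$ is among the trees available at $x$. A trial in it reaches $z_j(y)$, where the estimate is at most $Sr_j/2<R_j$. So every phase ends, and the estimate drops by a factor of at least $q$ or becomes $0$.

A phase with estimate $R_j$ has $O(\log n)$ trials, each of length at most $4\Lambda R_j$. The first estimate is at most $S$ times the distance from the source to $y$. Summing a geometric series, the stretch in $H$ is $O(\Lambda S\log n)=O(q^2\log^3n)=O(\log^4n)$.
\end{proof}

\appendix
\section{}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:shifts}]
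For (A) we may assume that $1\le m<n$. Condition on the $(m+1)$-st largest value $t$ among the $f_c(x)$, on the point that attains it, and on the set $I$ of the $m$ points with larger values. The variables $\xi_c$, $c\in I$, are then independent, each conditioned to exceed $t+d(c,x)$. By lack of memory, each $f_c(x)-t$ stochastically dominates an exponential variable of rate $\beta$. The event $|K(x)|>m$ requires all $m$ of these differences to be at most $s$. It therefore has probability at most $(1-e^{-\beta s})^m\le(\beta s)^m$.

The functions $f_c$ and $f$ are $1$-Lipschitz. In (B) this gives $f_{c(y)}(x)\ge f(y)-s/2\ge f(x)-s$. Item (C) follows from $f(x)\ge f_x(x)\ge0$. In (D),
\[
f_u(y)=f_u(x)+d(x,y)\ge f(x)+d(x,y)-s\ge f(y)-s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
By~\cite{ADDJS}, for every integer $k\ge1$ the graph $G$ has a spanning subgraph $G'$ with $d_{G'}\le(2k-1)d_G$ and with no cycle of at most $2k$ edges. Take $k=\lceil\log n\rceil$. If a subgraph of $G'$ had minimum degree at least $3$, its nonbacktracking walks of $k$ steps from one vertex would have at least $3\cdot2^{k-1}>n$ distinct endpoints. So we can repeatedly remove a vertex of degree at most $2$, orienting its remaining edges away from it. This orients $G'$ with outdegrees at most $2$.

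For a vertex $v$, list its in-neighbors $u_1,\ldots,u_m$ so that the lengths $l_i$ of the edges $u_iv$ are nondecreasing. Set $u_0=v$ and $l_0=0$. For $i\ge1$, put in $H$ an edge from $u_i$ to $u_{\lfloor i/2\rfloor}$ of length $l_i+l_{\lfloor i/2\rfloor}$, representing the walk through $v$.

A vertex gets at most three edges from each of its out-neighbors' lists and one from its own, so its degree is at most $7$. Moreover, $u_i$ is joined to $v$ by at most $1+\log n$ edges of $H$, each of length at most $2l_i$. Hence $d_G\le d_H\le2(1+\log n)\,d_{G'}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Move the weight of each vertex $v$ to a new leaf $v'$ attached to $v$. This leaf is simulated at $v$. The \emph{rank} of a vertex is the integer part of the logarithm of the total weight in its subtree. At most one child of a vertex has the same rank as that vertex. So the tree splits into maximal downward paths of constant rank. Every edge outside these paths has a \emph{drop} $h\ge1$, the difference between the ranks of its ends.

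Order the children of each vertex. Number the edges of drop $h$ that leave a given path from top to bottom, breaking ties by that order. If the path has rank $\rho$, these edges lead to disjoint subtrees of weight at least $2^{\rho-h}$ each, with total weight less than $2^{\rho+1}$. So there are fewer than $2^{h+1}$ of them.

The address of $v$ lists the pair (drop, number) for each edge of positive drop between the root and $v'$. A pair with drop $h$ has a self-delimiting code of $O(h)$ bits. The drops sum to at most $1+\log(W/\omega(v))$, which gives the stated length. The record of a vertex contains its rank, the ranks of its children, its position among its siblings, and which of its edges lead to its parent and to each child. This takes $O(\log\log n)$ bits.

For (A), the packet reads a pair $(h,i)$, follows the current path downward while counting edges of drop $h$, and leaves by the $i$-th one. When no pairs remain, it follows the current path to its end. For the address of $v$ this end is $v'$. If a requested edge does not exist, the packet stops where the search ends.

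For (B), the packet starts at $v'$. When it climbs an edge of drop $h\ge1$, it closes the open pair, if there is one, and opens a pair $(h,i)$. Here $i$ is the position of that edge among the edges of drop $h$ from the same parent. When it climbs an edge of drop $0$ while $(h,i)$ is open, it adds to $i$ the number of edges of drop $h$ from the vertex reached to its children. At the root it closes the open pair. The pairs, read in reverse order, form the address of $v$.
\end{proof}

\end{document}
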